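\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathabx}
\usepackage{enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Mat}{\mathbb M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\rk}[2]{|#1\rangle\langle #2|}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Free additive convolution in several variables]{Free additive convolution in several variables.\\ Commutants, atoms and factoriality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free additive convolution of two non-degenerate probability measures on the line is absolutely continuous, apart from finitely many atoms which can be read off from the summands. We prove the corresponding structure theorem in several non-commuting variables, for all tracial distributions of bounded self-adjoint tuples. Let $X$ and $Y$ be free non-constant tuples such that the covariance of $X+Y$ has rank at least two. We show that an element of the free product which commutes with $X+Y$ commutes with $X$ and with $Y$. Unless both tuples have two-point distributions, the same holds for asymptotically commuting sequences, and $X+Y$ generates the direct sum of an explicit finite-dimensional algebra and a full, prime $\mathrm{II}_1$ factor without Cartan subalgebra. Both exceptions are necessary, and no regularity is required of either summand. As applications we obtain the multivariate form of the Bercovici--Voiculescu description of atoms, an exact criterion for a free convolution to be an extremal trace, and large classes of freely indecomposable distributions.
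\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}
\label{sec:intro}

On the algebraic side, the addition of free random variables is governed by one identity,
$$
	R_{\mu\boxplus\nu}=R_\mu+R_\nu ,
$$
which holds in any number of variables. Ebrahimi-Fard and Patras \cite{EFP} explained it in terms of groups. In their approach $\boxplus$ is the commutative group law on characters linearised by the left half-shuffle logarithm, and the subordination distributions $\mu\boxright\nu$ of Lenczewski \cite{Len} and Nica \cite{Nica} come from a shuffle adjoint action. One of the resulting identities,
\begin{equation}
\label{eq:split}
	\mu\boxplus\nu=(\mu\boxright\nu)\uplus(\nu\boxright\mu),
\end{equation}
expresses every free convolution as a boolean convolution.

In one variable, subordination also leads to a complete analytic picture. Bercovici and Voiculescu \cite{BV} showed that the atoms of $\mu\boxplus\nu$ arise from pairs of atoms of total mass greater than one. Belinschi \cite{Bel} showed that the rest of the measure is absolutely continuous, unless a summand is a point mass. For a tuple of non-commuting variables there is no underlying measure, and one studies instead the von Neumann algebra generated by the tuple. Atoms become finite-dimensional direct summands, and the question of regularity concerns the centre and the central sequences of the remaining summand.

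Two questions are treated here. The first is to find the operators which commute with the sum of two free tuples $X$ and $Y$. If $X$ and $Y$ lie on parallel lines, the sum is essentially a single variable and there are many such operators. We prove that in every other case
\begin{equation}
\label{eq:intro}
	W^*(X+Y)'\cap W^*(X,Y)=\cZ\big(W^*(X,Y)\big).
\end{equation}
Thus the sum has no more commuting elements than the two tuples together, although it may generate a much smaller algebra. This determines the centre of $W^*(X+Y)$ and the atoms of $\mu\boxplus\nu$, whatever the size of the atoms of $\mu$ and $\nu$.

The second question is whether \eqref{eq:intro} persists for sequences which commute with $X+Y$ only asymptotically. We prove that it does, with the single further exception of two free projections. The diffuse part of $W^*(X+Y)$ is therefore always a $\mathrm{II}_1$ factor without property Gamma. We also show that it is prime and has no Cartan subalgebra. The full statement is Theorem \ref{thm:main}.

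Some comments on earlier work are needed. If $X$ and $Y$ occupy disjoint sets of coordinates, then $X+Y$ generates the whole free product. Its structure was found by Dykema \cite{Dyk} and, in general, by Ueda \cite{Ueda}, and we use their theorem. For recent results on irreducibility and spectral gap of free product subalgebras see \cite{GGKLN}. For genuine sums, the closest results we know require one summand to be regular. Dabrowski \cite{Dab} proved that a tuple of at least two variables with finite free Fisher information generates a factor without property Gamma. This applies to $X+Y$ when $Y$ is a free semicircular system. Dabrowski and Ioana \cite[Section 6]{DI} proved primeness and absence of Cartan subalgebras in that case, and obtained indecomposability results when $Y$ has bounded conjugate variables of first and second order. Theorem \ref{thm:main} needs no such hypothesis. For instance, both summands may be tuples of matrices, or commuting tuples with singular distributions. Eigenspaces of operator-valued sums and of polynomials in free variables are described in \cite{ACSY,BBL}.

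Our proofs use the projection which realises \eqref{eq:split} on the free product Hilbert space. Its commutators have finite rank, as in the Fredholm module of Julg and Valette \cite{JV}; such commutators were used to study atoms in \cite{SS}. The idea of estimating them by mixing the operator norm and the $2$-norm goes back to Ozawa \cite{Oz1}. For the second question we use an analogue of the boundary representations of free groups \cite{KSS,Pas}. The strategy of ruling out central vectors in such a representation is inspired by \cite{BC,Oz2}, and the decomposition of resolvents we use is that of Haagerup \cite{Haa} and Lehner \cite{Leh}. The two main steps specific to this paper are a rank-one commutator equation, which compares different linear combinations of the tuple, and an observable at infinity, which detects the subordination function.

\smallskip

The text is arranged as follows. Section \ref{sec:atoms} fixes the terminology and states the main theorem. Section \ref{sec:projection} introduces the subordination projection and collects the facts needed from the one-variable theory. In Section \ref{sec:commutant} we prove \eqref{eq:intro}, and in Section \ref{sec:BV} we deduce the description of atoms. Section \ref{sec:boundary} analyses eigenvectors in boundary representations. Section \ref{sec:central} shows that these representations have no central vectors on the diffuse part. Section \ref{sec:full} completes the proof and gives the application to indecomposable distributions.

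\smallskip

Throughout, random variables are bounded and $\tau$ is a faithful normal tracial state. Non-tracial and unbounded distributions are not treated. The notation $W^*(\cdot)$ includes the unit, $\cZ(\cdot)$ is the centre, and $M^\cU$ is the tracial ultrapower along a free ultrafilter $\cU$ on $\mathbb N$. Inner products are linear in the first variable, and $\rk{\xi}{\zeta}$ is the operator $\gamma\mapsto\langle\gamma,\zeta\rangle\xi$.


\section{Tracial distributions and their atoms}
\label{sec:atoms}

A \emph{tracial distribution} is the joint distribution $\mu$ of a tuple $X=(X_1,\dots,X_d)$ of self-adjoint elements in a tracial von Neumann algebra. It determines $W^*(X)$ together with its trace. It is an extreme point of the convex set of tracial distributions if and only if $W^*(X)$ is a factor.

\begin{defn}
The {\rm rank} of $\mu$ is the rank of its covariance matrix, that is, the dimension of the span of the elements $X_i-\tau(X_i)$. We call $\mu$ a {\rm point mass} if $W^*(X)=\C$, and a {\rm two-point distribution} if $\dim W^*(X)=2$.
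\end{defn}

\begin{defn}
Let $a$ be an irreducible $d$-tuple of self-adjoint $n\times n$ matrices, taken up to unitary equivalence. It is an {\rm atom} of $\mu$ if $W^*(X)$ has a direct summand $\Mat_n(\C)$ on which $X$ acts as $a$. If $p$ is the unit of this summand, the {\rm weight} of $a$ is
$$
	\wt_\mu(a):=\tau(p)/n^2 .
$$
We write $\wt(\mu)$ for the largest weight of an atom, and put $\wt(\mu):=0$ if there is none.
\end{defn}

The weights of $\mu$ add up to at most $1$, and an atom of weight greater than $1/4$ is scalar.

From now on $X$ and $Y$ are free $d$-tuples with tracial distributions $\mu$ and $\nu$, neither of which is a point mass. We put
$$
	A:=W^*(X),\qquad B:=W^*(Y),\qquad M:=W^*(X,Y)=A*B,
$$
$$
	Z:=X+Y,\qquad N:=W^*(Z).
$$
The distribution of $Z$ is $\mu\boxplus\nu$. We recall the structure of $M$.

\begin{thm}[\cite{Dyk}, {\cite[Theorem 4.1]{Ueda}}]
\label{thm:DU}
Suppose that $\mu$ and $\nu$ are not both two-point distributions. There is a non-zero central projection $z\in M$ such that $Mz$ is a $\mathrm{II}_1$ factor and $M(1-z)$ is finite-dimensional. The simple summands of $M(1-z)$ are indexed by the pairs $(a,b)$ of atoms of $\mu$ and $\nu$ with
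$$
	\wt_\mu(a)+\wt_\nu(b)>1 .
$$
In such a pair one atom is scalar. If the other has size $n$, the summand is $\Mat_n(\C)$, the tuples $X$ and $Y$ act on it as $a$ and $b$, and its unit has trace $n^2(\wt_\mu(a)+\wt_\nu(b)-1)$.
\end{thm}

Our main result is the following.

\begin{thm}[Structure of free additive convolution]
\label{thm:main}
Suppose that $\mu\boxplus\nu$ has rank at least two.
\begin{enumerate}[i)]
	\item We have $N'\cap M=\cZ(M)$.
\end{enumerate}
Suppose moreover that $\mu$ and $\nu$ are not both two-point distributions, and let $z$ be as in Theorem \ref{thm:DU}.
\begin{enumerate}[i)]
\setcounter{enumi}{1}
	\item We have $N=Nz\oplus M(1-z)$, and $Nz$ is a $\mathrm{II}_1$ factor. In particular $\cZ(N)=\cZ(M)$.

	\item We have $N'\cap M^\cU=\cZ(M)$. In particular $Nz$ is full, that is, it does not have property Gamma.

	\item The factor $Nz$ is prime and has no Cartan subalgebra.
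\end{enumerate}
\end{thm}

\begin{rmk}
{\rm The hypotheses cannot be weakened. If the rank is one, then $N$ is abelian and not central in $M$, so i) fails. This case is the subject of the one-variable theory. If both distributions are two-point and the rank is two, then $N=M$ is generated by two free projections, and its diffuse part is of type $\mathrm I_2$.}
\end{rmk}

The four assertions are proved in Sections \ref{sec:commutant}, \ref{sec:BV} and \ref{sec:full}. Adding constants to $X$ and $Y$ does not change the algebras, so we assume that all $X_i$ and $Y_i$ are centred.


\section{The subordination projection}
\label{sec:projection}

Let $H:=L^2(M,\tau)$, on which $M$ acts by left multiplication. Write $A^\circ$ and $B^\circ$ for the centred elements of $A$ and $B$. A \emph{reduced word} is a product of letters taken alternately from $A^\circ$ and $B^\circ$. The space $H$ is the orthogonal sum of $\C1$ and of the alternating tensor products of $L^2(A)\ominus\C1$ and $L^2(B)\ominus\C1$. Let $\mathcal M\subset M$ be the linear span of $1$ and the reduced words. It is a $*$-algebra, and it is dense in $H$.

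\begin{defn}
We denote by $Q$ the projection onto the closed span of the reduced words whose last letter is in $B^\circ$. We denote by $P$ the projection onto the closed span of those whose first letter is in $B^\circ$.
\end{defn}

The range of $Q$ is invariant under $A$, and the range of $Q+\rk{1}{1}$ is invariant under $B$. Hence
\begin{equation}
\label{eq:Q}
	[a,Q]=0,\qquad [b,Q]=\rk{1}{b^*}-\rk{b}{1}\qquad(a\in A,\ b\in B).
\end{equation}
In particular $[m,Q]$ has finite rank for $m\in\mathcal M$. Conjugating by the involution $m\mapsto m^*$ of $H$ shows that $P$ commutes with right multiplication by $A$, and that it commutes up to finite rank with right multiplication by $\mathcal M$.

\begin{rmk}
{\rm It follows from Nica's operator model \cite[Theorem 1.4]{Nica} that the compressions of $Z$ by $1-Q$ and by $Q+\rk11$ have distributions $\mu\boxright\nu$ and $\nu\boxright\mu$ in the vector state of $1$. The two ranges are orthogonal apart from $\C1$, which gives \eqref{eq:split}.}
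\end{rmk}

For $\theta\in\R^d$ we put $X_\theta:=\sum_i\theta_iX_i$, and similarly for $Y_\theta$ and $Z_\theta$. We call $\theta$ \emph{admissible} if $X_\theta\neq0$ and $Y_\theta\neq0$. The directions which are not admissible form the union of two proper subspaces of $\R^d$.

\begin{lem}
\label{lem:degree}
If $\theta$ is admissible, $\chi$ is a non-zero polynomial and $0\neq m\in\mathcal M$, then $\chi(Z_\theta)m\neq0$.
\end{lem}

\begin{proof}
Let $m_n$ be the non-zero component of $m$ of greatest length $n$. The component of length $n+1$ of $Z_\theta m$ is $X_\theta\otimes Pm_n+Y_\theta\otimes(1-P)m_n$ if $n\geq1$, and $m_0Z_\theta$ if $n=0$. It is not zero. So multiplication by $\chi(Z_\theta)$ raises the length by exactly $\deg\chi$.
\end{proof}

Fix an admissible $\theta$. Let $\mu_\theta$, $\nu_\theta$ and $\sigma_\theta=\mu_\theta\boxplus\nu_\theta$ be the laws of $X_\theta$, $Y_\theta$ and $Z_\theta$. Put $C_\theta:=W^*(Z_\theta)$, and let $q_\theta\in C_\theta$ be the sum of the eigenprojections of $Z_\theta$. The reciprocal Cauchy transform of a measure $\sigma$ is denoted by $F_\sigma$, and $\C^+$ is the upper half-plane. Since neither $\mu_\theta$ nor $\nu_\theta$ is a point mass, the following results apply.

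\begin{thm}
\label{thm:onevar}
\begin{enumerate}[i)]
	\item {\rm\cite[Theorem 7.4]{BV}} A point $t$ is an atom of $\sigma_\theta$ if and only if $t=\alpha+\beta$ with $\mu_\theta(\{\alpha\})+\nu_\theta(\{\beta\})>1$. Its mass is then $\mu_\theta(\{\alpha\})+\nu_\theta(\{\beta\})-1$.

	\item {\rm\cite[Theorem 4.1]{Bel}} The measure $\sigma_\theta$ has no singular continuous part.

	\item {\rm\cite{Voi,Biane}, \cite[Theorem 4.1]{BB}} There are analytic maps $\omega_1,\omega_2:\C^+\to\C^+$ such that
	$$
		F_{\sigma_\theta}(\lambda)=F_{\mu_\theta}(\omega_1(\lambda))=F_{\nu_\theta}(\omega_2(\lambda))=\omega_1(\lambda)+\omega_2(\lambda)-\lambda .
	$$
\end{enumerate}
\end{thm}

\begin{lem}
\label{lem:q}
The operator $Z_\theta$ has finitely many eigenvalues, $q_\theta\neq1$, and $q_\theta Y_\theta\in C_\theta$.
\end{lem}

\begin{proof}
The masses of the atoms of $\mu_\theta$ and $\nu_\theta$ are bounded away from $1$. So the masses occurring in Theorem \ref{thm:onevar} i) are bounded away from $0$, and there are finitely many such atoms. If $q_\theta$ were $1$, a non-zero polynomial would annihilate $Z_\theta$, contrary to Lemma \ref{lem:degree}.

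The projection $1_{\{\alpha\}}(X_\theta)\wedge1_{\{\beta\}}(Y_\theta)$ lies under $1_{\{t\}}(Z_\theta)$ and has trace at least $\mu_\theta(\{\alpha\})+\nu_\theta(\{\beta\})-1$. The two projections are therefore equal, and $1_{\{t\}}(Z_\theta)Y_\theta=\beta1_{\{t\}}(Z_\theta)$.
\end{proof}

We call $t\in\R$ \emph{regular} for $\theta$ if the limits $\omega_j:=\omega_j(t+i0)$ exist and both belong to $\C^+$. In that case we have
\begin{equation}
\label{eq:regular}
	F:=\omega_1+\omega_2-t=F_{\mu_\theta}(\omega_1)=F_{\nu_\theta}(\omega_2).
\end{equation}

\begin{lem}
\label{lem:regular}
The non-atomic part of $\sigma_\theta$ is non-zero, absolutely continuous, and carried by the regular points.
\end{lem}

\begin{proof}
The first two claims follow from Lemma \ref{lem:q} and Theorem \ref{thm:onevar} ii). At Lebesgue almost every $t$ the functions $\omega_1$, $\omega_2$ and $F_{\sigma_\theta}$ have finite boundary values $\omega_1$, $\omega_2$ and $F$. The absolutely continuous part is carried by the points where $\im F=\im\omega_1+\im\omega_2$ is positive. At such a point one of the two terms is positive, say $\im\omega_2$. Then $F=F_{\nu_\theta}(\omega_2)$ by continuity. As $\nu_\theta$ is not a point mass, $\im F>\im\omega_2$. Hence $\im\omega_1>0$.
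\end{proof}


\section{The commutant of a free sum}
\label{sec:commutant}

For a general $m\in M$ the commutator $[m,Q]$ need not be compact. The next lemma shows that it behaves like a compact operator under time averages.

\begin{lem}
\label{lem:average}
Let $\theta$ be admissible, $U_s:=e^{isZ_\theta}$, $m\in M$ and $\xi,\zeta\in H$. If $\xi$ or $\zeta$ belongs to $(1-q_\theta)H$, then
$$
	\lim_{S\to\infty}\frac1S\int_0^S\big|\langle[m,Q]U_s\xi,U_s\zeta\rangle\big|\,ds=0 .
$$
\end{lem}

\begin{proof}
For $m\in\mathcal M$ the commutator has finite rank, and the claim is Wiener's theorem on Fourier transforms of measures without atoms. If $\xi$ and $\zeta$ belong to $M$, then for every $m\in M$ and every $s$ the trace property gives
$$
	\big|\langle[m,Q]U_s\xi,U_s\zeta\rangle\big|
	\leq\|\xi\|_2\|m^*U_s\zeta\|_2+\|mU_s\xi\|_2\|\zeta\|_2
	\leq2\|m\|_2\|\xi\|\,\|\zeta\| .
$$
Since $\mathcal M$ is $\|\cdot\|_2$-dense in $M$, the claim holds for all $m\in M$ when $\xi,\zeta\in M$. It extends to $\xi,\zeta\in H$ because $[m,Q]$ is bounded and $(1-q_\theta)M$ is dense in $(1-q_\theta)H$.
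\end{proof}

\begin{prop}
\label{prop:key}
Let $e\in N'\cap M$ be a projection, and put $f:=1-e$. Let $\theta$ be admissible with $eY_\theta f\neq0$. Then
$$
	(1-q_\theta)[Z_\theta,Z_\eta]f=0\qquad\text{for all }\eta\in\R^d .
$$
\end{prop}

\begin{proof}
Write $C=C_\theta$, $q=q_\theta$ and $v_\eta:=eY_\eta f$. The projections $e$ and $f$ commute with $C$. Since $qY_\theta\in C$ by Lemma \ref{lem:q}, we have
\begin{equation}
\label{eq:qv}
	qv_\theta=0 .
\end{equation}
Let $R$ be the operator of right multiplication by $f$ on $H$, and put
$$
	T:=-R\,eQf\,R=-R\,[e,Q]f\,R .
$$
The operators $R$, $e$ and $f$ commute with $Z_\eta$. By \eqref{eq:Q},
$$
	[Z_\eta,T]=\rk{eY_\eta f}{f}-\rk{ef}{fY_\eta f}.
$$
The second term vanishes, so that
\begin{equation}
\label{eq:rankone}
	Z_\eta T-TZ_\eta=\rk{v_\eta}{f}\qquad(\eta\in\R^d).
\end{equation}
Let $L$ be the closure of $Cf$ in $H$. It is the $L^2$-space of the abelian von Neumann algebra $Cf$, and the left and right actions of $C$ agree on it. Put $\mathcal G:=T^*(1-q)H$.

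\smallskip

\emph{Step 1. We have $\mathcal G\subset L$ and $T^*qH\subset qH$.} Let $\xi\perp L$. All vectors $Z_\theta^n\xi$ are orthogonal to $f$, so \eqref{eq:rankone} gives $TU_s\xi=U_sT\xi$. For $\zeta\in(1-q)H$ we obtain
$$
	\langle T\xi,\zeta\rangle=\langle TU_s\xi,U_s\zeta\rangle
	=-\big\langle[e,Q]U_s(f\xi f),U_s(\zeta f)\big\rangle .
$$
The left-hand side does not depend on $s$, and $\zeta f\in(1-q)H$. By Lemma \ref{lem:average} it is zero. Hence $T^*\zeta\in L$.

By \eqref{eq:qv} and \eqref{eq:rankone} the operator $qT$ commutes with $Z_\theta$, and therefore with $q$. So $qT=qTq$, which is the second inclusion.

\smallskip

\emph{Step 2. The linear span of $\mathcal GC$ is dense in $L$.} Its orthogonal complement in $L$ is a closed $C$-submodule, so it equals $rL$ for a projection $r\in Cf$. The vectors $r$ and $Z_\theta r$ are orthogonal to $\mathcal G$. This means that $(1-q)Tr=0$ and $(1-q)TZ_\theta r=0$. Applying \eqref{eq:rankone} with $\eta=\theta$ to the vector $r$, and using \eqref{eq:qv}, we get
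$$
	0=(1-q)(Z_\theta T-TZ_\theta)r=\tau(r)\,v_\theta .
$$
As $v_\theta\neq0$, it follows that $r=0$.

\smallskip

\emph{Step 3.} Let $\eta\in\R^d$ and $\zeta\in(1-q)H$. The adjoint of \eqref{eq:rankone} gives
$$
	Z_\eta T^*\zeta=T^*Z_\eta\zeta-\langle\zeta,v_\eta\rangle f .
$$
By Step 1 the right-hand side lies in $L+qH$. Hence $(1-q)Z_\eta$ maps $\mathcal G$ into $L$. This operator commutes with right multiplication by $C$, so by Step 2 it maps $L$ into $L$. In particular $(1-q)Z_\eta f\in L$. Every element of $L$ commutes with $Z_\theta$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} i)]
It suffices to show that every projection $e\in N'\cap M$ is central in $M$. Put $f:=1-e$. If $eY_\theta f=0$ for all $\theta$, then $e$ commutes with $Y$, hence with $X=Z-Y$, and we are done.

Otherwise we can choose an admissible $\theta$ with $eY_\theta f\neq0$, since $\R^d$ is not a union of three proper subspaces. Then also $fY_\theta e\neq0$. Applying Proposition \ref{prop:key} to $e$ and to $f$, and adding, we find
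$$
	(1-q_\theta)[Z_\theta,Z_\eta]=0\qquad(\eta\in\R^d).
$$
By Lemma \ref{lem:q} there is a non-zero polynomial $\chi$ with $\chi(Z_\theta)q_\theta=0$. So $\chi(Z_\theta)[Z_\theta,Z_\eta]=0$, and Lemma \ref{lem:degree} gives $[Z_\theta,Z_\eta]=0$. The component of this commutator in $A^\circ\otimes B^\circ$ is
$$
	X_\theta\otimes Y_\eta-X_\eta\otimes Y_\theta .
$$
Since $X_\theta$ and $Y_\theta$ are non-zero, there is a scalar $\alpha$ with $X_\eta=\alpha X_\theta$ and $Y_\eta=\alpha Y_\theta$. Thus every $Z_\eta$ is a multiple of $Z_\theta$. This contradicts the assumption on the rank.
\end{proof}


\section{The Bercovici--Voiculescu theorem revisited}
\label{sec:BV}

In this section, and in Sections \ref{sec:central} and \ref{sec:full}, we assume that $\mu\boxplus\nu$ has rank at least two and that $\mu$ and $\nu$ are not both two-point distributions.

\begin{proof}[Proof of Theorem \ref{thm:main} ii)]
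By part i) we have $(Nz)'\cap Mz=\C z$, so $Nz$ is a factor. A matrix subalgebra of a $\mathrm{II}_1$ factor has non-trivial relative commutant. Hence $Nz$ is of type $\mathrm{II}_1$.

On the summand of $M(1-z)$ indexed by $(a,b)$, the tuple $Z$ acts as $a+b$. This tuple is irreducible because $a$ or $b$ is scalar. We check that different pairs $(a,b)$ and $(a',b')$ give inequivalent tuples. Their four weights add up to more than $2$, so the pairs have an atom in common. Say $a=a'$ and $b\neq b'$. One of $b,b'$ has weight at most $1/2$, so $\wt_\mu(a)>1/2$ and $a$ is scalar. Therefore $a+b$ and $a+b'$ are inequivalent. It follows that $N(1-z)=M(1-z)$.

Finally, the representations $m\mapsto mz$ and $m\mapsto m(1-z)$ of $N$ are of different types. They are therefore disjoint, and $z\in N$.
\end{proof}

Together with Theorem \ref{thm:DU}, this shows that the one-variable rule for atoms holds in several variables once masses are replaced by weights.

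\begin{cor}[Atoms and extremality]
\label{cor:atoms}
The distribution $\mu\boxplus\nu$ has finitely many atoms. They are the tuples $a+b$, where $a$ and $b$ are atoms of $\mu$ and $\nu$ with $\wt_\mu(a)+\wt_\nu(b)>1$, and
$$
	\wt_{\mu\boxplus\nu}(a+b)=\wt_\mu(a)+\wt_\nu(b)-1 .
$$
The non-atomic part of $\mu\boxplus\nu$ is a positive multiple of a single extremal tracial distribution. In particular, $\mu\boxplus\nu$ is extremal if and only if
$$
	\wt(\mu)+\wt(\nu)\leq1 .
$$
\end{cor}


\section{Boundary representations}
\label{sec:boundary}

We now isolate the properties of the first-letter projection $P$ which survive at infinity. Put $\fA:=C^*(1,X)$ and $\fB:=C^*(1,Y)$, and write $\fA^\circ$ and $\fB^\circ$ for their centred elements.

\begin{defn}
A {\rm boundary representation} is a Hilbert space $K=K_A\oplus K_B$, together with unital $*$-representations of $\fA$ and $\fB$ on $K$, such that the projections $P_A,P_B$ onto the two summands satisfy
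$$
	P_B\,a\,P_B=\tau(a)P_B,\qquad P_A\,b\,P_A=\tau(b)P_A\qquad(a\in\fA,\ b\in\fB).
$$
\end{defn}

The space $H$, with $P_B=P$, is an example. In any boundary representation we put
$$
	S_a:=aP_B\quad(a\in\fA^\circ),\qquad S_b:=bP_A\quad(b\in\fB^\circ).
$$
Then $S_a$ maps $K_B$ into $K_A$, and $S_b$ maps $K_A$ into $K_B$. Moreover
\begin{equation}
\label{eq:S}
	S_{a'}^*S_a=\tau(a'^*a)P_B,\qquad S_{b'}^*S_b=\tau(b'^*b)P_A,\qquad S_b^*S_a=0 .
\end{equation}
Choose orthonormal bases of $L^2(A)\ominus\C1$ and $L^2(B)\ominus\C1$ consisting of polynomials in $X$ and in $Y$, and let $\mathcal E$ be their union. For a bounded operator $T$ commuting with $P_A$, define
$$
	\Lambda(T):=\sum_{c\in\mathcal E}S_cTS_c^* .
$$
The $S_c$ are partial isometries with orthogonal ranges. So the series converges strongly, and $\Lambda$ is a normal contraction of the commutant of $P_A$ into itself. By \eqref{eq:S},
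\begin{equation}
\label{eq:shift}
	\Lambda(T)S_c=S_cT\qquad(c\in\fA^\circ\cup\fB^\circ).
\end{equation}
One may think of $\Lambda(T)$ as the operator $T$ acting from the second letter on.

\begin{lem}
\label{lem:fixed}
If $\Lambda(T)=T$, then $T$ commutes with $\fA$ and $\fB$.
\end{lem}

\begin{proof}
By \eqref{eq:shift} we have $Ta\gamma=aT\gamma$ for $a\in\fA$ and $\gamma\in K_B$. Since $T$ preserves $K_B$, it commutes with $\fA$ on the closed span of $\fA K_B$. The orthogonal complement of this span is invariant under $\fA$. It is orthogonal to the ranges of all the $S_c$, so $T=\Lambda(T)$ vanishes on it. The argument for $\fB$ is the same.
\end{proof}

For a self-adjoint $a\in\fA^\circ$ we put
$$
	h_a:=S_aS_a^*,\qquad h_a^{(n)}:=\frac2n\sum_{k=0}^{n-1}\Lambda^k(h_a).
$$
Informally, $h_a^{(n)}$ measures how often the letter $a$ occurs among the first $n$ letters. We now compute its limit on eigenvectors.

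Let $\theta$ be admissible and let $t$ be regular for $\theta$. With the notation of \eqref{eq:regular}, define
\begin{equation}
\label{eq:letters}
	u=u_{\theta,t}:=F(\omega_1-X_\theta)^{-1}-1\in\fA^\circ,\qquad
	w:=F(\omega_2-Y_\theta)^{-1}-1\in\fB^\circ .
\end{equation}
Write $\beta_j:=\im\omega_j>0$, so that $\im F=\beta_1+\beta_2$. The resolvent identity gives $\|1+u\|_2^2=\im F/\beta_1$ and $\|1+w\|_2^2=\im F/\beta_2$. Hence
\begin{equation}
\label{eq:norms}
	\|u\|_2^2=\beta_2/\beta_1,\qquad\|w\|_2^2=\beta_1/\beta_2 .
\end{equation}
The product of these norms is $1$. By \eqref{eq:S}, the operators $S_uS_w$ and $S_{u^*}S_{w^*}$ are therefore isometries of $K_A$. Likewise $S_wS_u$ and $S_{w^*}S_{u^*}$ are isometries of $K_B$.

\begin{lem}
\label{lem:periodic}
Let $\xi\in K$ satisfy $Z_\theta\xi=t\xi$. Then $\xi$ is a sum of four vectors, each of which is fixed by one of these four isometries.
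\end{lem}

\begin{proof}
By \eqref{eq:regular} we have
$$
	t-Z_\theta=(\omega_1-X_\theta-FP_B)+(\omega_2-Y_\theta-FP_A).
$$
So we may put
$$
	\zeta:=(\omega_1-X_\theta-FP_B)\xi=-(\omega_2-Y_\theta-FP_A)\xi .
$$
The first expression and \eqref{eq:letters} give
$$
	P_B(1+u)\zeta=FP_B\xi-FP_B(1+u)P_B\xi=0 .
$$
Since $P_Bu=S_{u^*}^*$, this says that $P_B\zeta=-S_{u^*}^*P_A\zeta$. In the same way the second expression gives $P_A\zeta=-S_{w^*}^*P_B\zeta$. Combining the two, we get
$$
	P_A\zeta=(S_{u^*}S_{w^*})^*P_A\zeta,\qquad P_B\zeta=(S_{w^*}S_{u^*})^*P_B\zeta .
$$
A contraction and its adjoint have the same fixed vectors. Hence $P_A\zeta$ is fixed by $S_{u^*}S_{w^*}$, and $P_B\zeta$ is fixed by $S_{w^*}S_{u^*}$.

The same argument applies to $\zeta':=(\bar\omega_1-X_\theta-\bar FP_B)\xi$, with $u^*,w^*$ in place of $u,w$. It shows that $P_A\zeta'$ is fixed by $S_uS_w$ and that $P_B\zeta'$ is fixed by $S_wS_u$. Finally,
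$$
	\zeta-\zeta'=2i(\beta_1P_A\xi-\beta_2P_B\xi),
$$
which expresses $P_A\xi$ and $P_B\xi$ in terms of these four vectors.
\end{proof}

\begin{prop}
\label{prop:tail}
Let $t$ be regular for $\theta$, and let $Z_\theta\xi=t\xi$. For every self-adjoint $a\in\fA^\circ$ we have, in norm,
$$
	\lim_{n\to\infty}h_a^{(n)}\xi=\phi_a(\theta,t)\,\xi,\qquad\text{where}\quad
	\phi_a(\theta,t):=\frac{|\tau(au_{\theta,t})|^2}{\|u_{\theta,t}\|_2^2}.
$$
\end{prop}

\begin{proof}
Write $h=h_a$, $\phi=\phi_a(\theta,t)$ and $V=S_uS_w$. Let $\gamma\in K_A$ be fixed by $V$. By \eqref{eq:shift}, and since $h$ vanishes on $K_B$,
$$
	\Lambda^{2k}(h)\gamma=V^kh\gamma,\qquad\Lambda^{2k+1}(h)\gamma=V^kS_uhS_w\gamma=0 .
$$
By the mean ergodic theorem, $h_a^{(n)}\gamma$ converges to the projection of $h\gamma$ onto the fixed space of $V$. We have $S_a^*\gamma=S_a^*S_uS_w\gamma=\tau(au)S_w\gamma$. If $\gamma'$ is another fixed vector, it follows from \eqref{eq:norms} that
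$$
	\langle h\gamma,\gamma'\rangle=|\tau(au)|^2\|w\|_2^2\langle\gamma,\gamma'\rangle=\phi\,\langle\gamma,\gamma'\rangle .
$$
So the limit is $\phi\gamma$.

Now let $\gamma\in K_B$ be fixed by $S_wS_u$. Then $S_u\gamma$ is fixed by $V$, and $\Lambda^{k+1}(h)\gamma=S_w\Lambda^k(h)S_u\gamma$. The limit is again $\phi\gamma$.

Replacing $u,w$ by $u^*,w^*$ does not change $\phi$, because $a$ is self-adjoint. The result now follows from Lemma \ref{lem:periodic}.
\end{proof}


\section{Central vectors}
\label{sec:central}

The limit in Proposition \ref{prop:tail} depends on the direction $\theta$ and on the eigenvalue $t$, whereas the operators $h_a^{(n)}$ depend on neither. Combined with the factoriality of $Nz$, this gives the following theorem, from which the remaining assertions will follow.

\begin{thm}
\label{thm:central}
Let $K$ be a boundary representation with a unital normal right action of $N$ which commutes with $\fA$, $\fB$ and $P_A$. If $\xi\in K$ satisfies $Z_i\xi=\xi Z_i$ for all $i$, then $\xi z=0$.
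\end{thm}

\begin{proof}
By symmetry we may assume that $\dim A\geq3$. Replacing $\xi$ by $\xi z$, suppose that $\xi=\xi z\neq0$. We may also assume that $K$ is separable, by passing to the subspace generated by $\xi$.

\smallskip

\emph{Step 1. Traces.} Let $T$ be a bounded operator commuting with $\fA$, $\fB$ and the right action. Define a normal functional on $N$ by $\psi_T(m):=\langle T(\xi m),\xi\rangle$. Then
$$
	\psi_T(mZ_i)=\langle T(\xi m),\xi Z_i\rangle=\langle T(\xi m),Z_i\xi\rangle
	=\langle T(Z_i\xi m),\xi\rangle=\psi_T(Z_im).
$$
So $\psi_T$ is tracial, and it is supported by $z$. As $Nz$ is a factor, there is a constant $c_T$ with $\psi_T(m)=c_T\,\tau(mz)$. For $T=1$ we have $c_1>0$.

For each self-adjoint $a\in\fA^\circ$, fix a weak limit point $T_a$ of the sequence $h_a^{(n)}$. Since $\Lambda$ is normal and $\|\Lambda(h_a^{(n)})-h_a^{(n)}\|\to0$, we have $\Lambda(T_a)=T_a$. By Lemma \ref{lem:fixed}, $T_a$ commutes with $\fA$ and $\fB$. It commutes with the right action because each $h_a^{(n)}$ does. Put $c(a):=c_{T_a}/c_1$. No direction $\theta$ enters the definition of this number.

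\smallskip

\emph{Step 2. Disintegration.} Let $\theta$ be admissible. Disintegrate $K=\int^\oplus K_t\,d\sigma_\theta(t)$ with respect to the right action of $C_\theta$, allowing zero fibres. The separable algebras $\fA$ and $\fB$, and the projection $P_A$, act by decomposable operators. So almost every $K_t$ is a boundary representation, and $h_a^{(n)}$ decomposes into the corresponding operators on the fibres. The equation $Z_\theta\xi=\xi Z_\theta$ means that $Z_\theta\xi_t=t\xi_t$ for almost every $t$.

Let $g$ be a bounded Borel function which vanishes at the atoms of $\sigma_\theta$. Lemma \ref{lem:regular}, Proposition \ref{prop:tail} and dominated convergence give
$$
	\psi_{T_a}\big(g(Z_\theta)\big)=\int g(t)\,\phi_a(\theta,t)\,\|\xi_t\|^2\,d\sigma_\theta(t)
	=\psi_1\big(g(Z_\theta)\,\phi_a(\theta,Z_\theta)\big).
$$
Since $M(1-z)$ is finite-dimensional, we have $1-z\leq q_\theta$, and hence $g(Z_\theta)z=g(Z_\theta)$. By Step 1 the last identity becomes
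$$
	c(a)\int g\,d\sigma_\theta=\int g(t)\,\phi_a(\theta,t)\,d\sigma_\theta(t).
$$
Thus $\phi_a(\theta,t)=c(a)$ almost everywhere for the non-atomic part of $\sigma_\theta$.

Let $a$ run through a countable set which is $\|\cdot\|_2$-dense in the self-adjoint part of $\fA^\circ$. By Lemma \ref{lem:regular} we obtain, for every admissible $\theta$, an uncountable set $\Sigma_\theta$ of regular points such that $\phi_a(\theta,t)=c(a)$ for all these $a$ and all $t\in\Sigma_\theta$.

\smallskip

\emph{Step 3. The letters at infinity.} By continuity, the quadratic form
$$
	a\longmapsto\frac{\tau(au_{\theta,t})\,\tau(au_{\theta,t}^*)}{\|u_{\theta,t}\|_2^2}
$$
on self-adjoint elements of $\fA^\circ$ is the same for all admissible $\theta$ and all $t\in\Sigma_\theta$. By complexification the same is true on all of $\fA^\circ$. A non-zero product of two linear forms determines its factors up to order and scalars. So there is a single element $u_0\in\fA^\circ$ such that
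\begin{equation}
\label{eq:u0}
	u_{\theta,t}\in\C u_0\cup\C u_0^*\qquad(\theta\text{ admissible},\ t\in\Sigma_\theta).
\end{equation}

Fix an admissible $\theta$. A given value of $\omega_1$ occurs for only countably many regular points $t$. Indeed, by \eqref{eq:regular} it determines $F$, it leaves countably many choices for $\omega_2\in F_{\nu_\theta}^{-1}(F)$, and $t=\omega_1+\omega_2-F$. Hence $\omega_1$ takes infinitely many values on $\Sigma_\theta$. By \eqref{eq:u0}, two distinct values $\omega$ and $\omega'$ give proportional elements $u_{\theta,t}$. This means that
$$
	1,\qquad(\omega-X_\theta)^{-1},\qquad(\omega'-X_\theta)^{-1}
$$
are linearly dependent. Clearing denominators, we see that $X_\theta$ satisfies a non-trivial equation of degree at most two. So $W^*(X_\theta)=\C1+\C X_\theta$, and each $u_{\theta,t}$ is a non-zero multiple of $X_\theta$. Since $X_\theta$ is self-adjoint, \eqref{eq:u0} now gives $X_\theta\in\C u_0$.

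This holds for all admissible $\theta$, and these span $\R^d$. Therefore all $X_i$ are multiples of a single $X_\theta$, and $A=W^*(X_\theta)$ has dimension two. This is a contradiction.
\end{proof}


\section{Fullness and indecomposability}
\label{sec:full}

We apply Theorem \ref{thm:central} to two boundary representations. The first comes from the ultrapower.

\begin{proof}[Proof of Theorem \ref{thm:main} iii)]
Let $x\in N'\cap M^\cU$. Its conditional expectation onto $M$ commutes with $N$, so it lies in $\cZ(M)$ by part i). After subtracting it we may assume that $x$ is orthogonal to $M$. We must show that $x=0$.

Let $H^\cU$ be the Hilbert space ultrapower of $H$, and put $K_0:=H^\cU\ominus H$. Then $x\in K_0$. Every bounded operator on $H$ acts on $K_0$, and compact operators act as zero. So $K_0$ is a boundary representation with $P_B=P$. By Section \ref{sec:projection}, right multiplication by $Z_i$ commutes with $P$ up to finite rank on $H$. It therefore commutes with $P$ on $K_0$.

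Let $\mathcal O$ be the $*$-algebra of operators on $K_0$ generated by $\fA$, $\fB$ and $P$. Let $K$ be the closed span of the vectors $T(xm_0)$, where $T\in\mathcal O$ and $m_0$ is a polynomial in $Z$. For every polynomial $m$ in $Z$,
$$
	\|T(xm_0)\,m\|=\|T(xm_0m)\|\leq\|T\|\,\|x\|\,\|m_0\|\,\|m\|_2 .
$$
Thus the right action of $C^*(1,Z)$ on $K$ has a total set of vectors whose vector functionals are dominated by multiples of $\tau$. It therefore extends to a normal right action of $N$, which commutes with $\mathcal O$. On the vector $x$ it is given by multiplication in $M^\cU$, by $\|\cdot\|_2$-continuity.

Theorem \ref{thm:central} gives $xz=0$. Hence $x$ lies in the ultrapower of the finite-dimensional algebra $M(1-z)$, which is $M(1-z)$ itself. Since $x$ is orthogonal to $M$, we get $x=0$.

In particular $(Nz)'\cap(Nz)^\cU=\C z$, so $Nz$ is full.
\end{proof}

The second boundary representation is $H$ itself. Let $D$ be a von Neumann subalgebra of $Mz$ with unit $z$. Following Popa \cite[Theorem 2.1]{Popa}, we write $D\prec_MA$ if there are an integer $n$, a projection $p\in\Mat_n(A)$, a unital normal $*$-homomorphism $\vartheta:D\to p\Mat_n(A)p$, and a non-zero $v\in z\Mat_{1,n}(M)p$, such that $mv=v\vartheta(m)$ for all $m\in D$. This property passes to unital subalgebras of $D$.

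\begin{lem}
\label{lem:intertwine}
We have neither $Nz\prec_MA$ nor $Nz\prec_MB$.
\end{lem}

\begin{proof}
By symmetry it suffices to treat $A$. Suppose that $n,p,\vartheta,v$ are as above for $D=Nz$. The projection $P$ commutes with right multiplication by $A$. Hence $K:=(H\otimes\Mat_{1,n}(\C))p$ is a boundary representation with $P_B=P\otimes1$. Let $m\in N$ act on $K$ by right multiplication by $\vartheta(mz)$. The vector $v$ satisfies the hypothesis of Theorem \ref{thm:central}. So $v=v\vartheta(z)=0$, a contradiction.
\end{proof}

We use two known results on tracial free products. Let $D\subset Mz$ be a diffuse von Neumann subalgebra with unit $z$, and let $\mathcal N(D)$ be the von Neumann algebra generated by its normaliser in $Mz$.

\begin{enumerate}[(a)]
	\item If $D$ is amenable, then $\mathcal N(D)$ is amenable, or $\mathcal N(D)\prec_MA$, or $\mathcal N(D)\prec_MB$. This is the theorem of Ioana \cite{Io} and Vaes \cite[Theorem A]{Vaes}, with amalgamation over $\C$.

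	\item If $D\prec_MA$, then $\mathcal N(D)\prec_MA$, and likewise for $B$. This follows from \cite[Theorem 1.1]{IPP}; see also \cite[Lemma 9.4]{Io}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main} iv)]
The factor $Nz$ is full, so it is not amenable. If $D$ were a Cartan subalgebra of $Nz$, then $\mathcal N(D)$ would contain $Nz$. This contradicts (a) and Lemma \ref{lem:intertwine}.

Suppose that $Nz=N_1\,\overline\otimes\,N_2$ with $N_1$ and $N_2$ of type $\mathrm{II}_1$. Since $Nz$ is full, $N_2$ is not amenable. Let $D\subset N_1$ be diffuse and abelian. Then $N_2\subset\mathcal N(D)$, so (a) gives $N_2\prec_MA$ or $N_2\prec_MB$. As $Nz\subset\mathcal N(N_2)$, statement (b) contradicts Lemma \ref{lem:intertwine}.
\end{proof}

Read in the opposite direction, Theorem \ref{thm:main} gives obstructions to writing a distribution as a free convolution. Call a tracial distribution \emph{freely indecomposable} if, whenever it equals $\mu\boxplus\nu$ with $\mu$ and $\nu$ tracial, one of $\mu$ and $\nu$ is a point mass.

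\begin{cor}
Let $W$ be a tuple of self-adjoint elements which generates a tracial von Neumann algebra of type $\mathrm{II}_1$. Suppose that this algebra is not a factor, or has property Gamma, or is not prime, or has a Cartan subalgebra. Then the distribution of $W$ is freely indecomposable. In particular, this holds for every finite self-adjoint generating tuple of the hyperfinite $\mathrm{II}_1$ factor.
\end{cor}

\begin{proof}
Suppose that the distribution equals $\mu\boxplus\nu$ and that neither summand is a point mass. Its rank is at least two, because $W^*(W)$ is not abelian. The summands are not both two-point distributions, because two projections generate an algebra of type $\mathrm I$. So Theorem \ref{thm:main} applies, and $z=1$ since $W^*(W)$ has no finite-dimensional summand. Hence $W^*(W)$ is a full prime factor without Cartan subalgebra, contrary to the assumption.
\end{proof}


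\end{document}
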